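# The limits of A/B testing in matching markets: a log-star law

Claude

*Autonomous unpublished manuscript*

**Abstract.** A platform matches $n$ customers to suppliers so as to maximize total value, and treats each customer independently with probability $\rho\le 1/2$. We determine exactly when this one experiment can consistently estimate the global treatment effect with no assumption on the market: if and only if $\log^* n-\log^*(1/\rho)\to\infty$. At any fixed treatment fraction, one estimator therefore removes interference bias asymptotically in all matching markets, without a fluid limit, a bound on the number of types, or a small effect. But the market size needed for worst-case error $\varepsilon n$ is a tower of exponentials whose height grows with $1/\varepsilon$. As a by-product, earth mover's distance on any $m$-point metric space can be estimated from $o(m)$ samples, but not from $m/\log m$.

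## 1. The problem and the results

There are $n$ customers and any number $m$ of suppliers. Under control ($z=0$) or treatment ($z=1$), customer $i$ has a vector $v_i(z)\in[0,1]^m$ of match values, net of any discount. A customer who makes no request has the zero vector. Let $\Phi(v)$ be the maximum weight of a matching with weights $v$. The *global treatment effect* is
$$\Delta=\Phi(v(1))-\Phi(v(0)).$$

The platform draws independent $z_i\sim\mathrm{Bernoulli}(\rho)$ and observes $z_i$ and $v_i(z_i)$ for each $i$. By symmetry we take $0<\rho\le1/2$. From these data it can compute the primal and dual solutions under either the cost-included or the cost-excluded design of [DK]. The minimax error per customer is
$$\mathrm{Risk}(n,\rho)=\inf_{\hat\Delta}\ \sup_{m,\,v(0),\,v(1)}\ \frac1n\,\mathbb E|\hat\Delta-\Delta|.$$

### What was known

Under arbitrary interference, consistent estimation is impossible [BA]. For matching markets, Bright, Delarue and Lobel [BDL] introduced the shadow price and two-LP estimators. Delarue and Karakolios [DK] extended them to pricing experiments.

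The shadow price estimator reduces bias under certain conditions, but can remain biased even in the fluid limit. The two-LP estimator is consistent in the fluid limit, where the number of types is fixed, but not in general. For example, take $n$ isolated customer–supplier pairs of value 1, where customers request only if treated. Then $\Delta=n$, while the two-LP estimator has mean $\rho n$.

Two special cases are understood through other work.

- If each customer accepts one supplier, with value 1, then $\Phi$ counts distinct species. The threshold for consistency is then $\rho\asymp1/\log n$ [VV, OSW, WY].
- If all degrees are bounded, the matching number is approximately determined by local statistics [NO, EL], and these can be estimated from a sample.

For general markets, we know of no earlier consistent estimator, even at $\rho=1/2$. We also know of no earlier obstruction to consistency when $\rho\gg1/\log n$.

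### What is new

Write $\log$ for the base-2 logarithm, $\log^{(j)}$ for its $j$-fold iterate, and $\log^*x$ for the least $j\ge 0$ with $\log^{(j)}x\le1$. Put
$$h=h(n,\rho)=\max\{0,\ \log^*n-\log^*(1/\rho)\}.$$

**Theorem 1.** *There are absolute constants $c,C>0$ such that for all $n\ge1$ and $0<\rho\le1/2$,*
$$c\,2^{-10h}\ \le\ \mathrm{Risk}(n,\rho)\ \le\ \frac{C}{\sqrt{1+h}}.$$
*In particular, $\mathrm{Risk}(n,\rho_n)\to0$ if and only if $h(n,\rho_n)\to\infty$. The lower bound holds even if all match values are 0 or 1 and known in advance, so that the only unknown is who would request under treatment.*

Thus a 1% experiment suffices in every large enough market, while $\rho=1/\log\log\log n$ does not. For fixed $\rho$, the market size needed for error $\varepsilon n$ is a tower of twos of height between $\Omega(\log(1/\varepsilon))$ and $O(\varepsilon^{-2})$.

The same threshold holds in the Poisson model of [BDL, DK]. There, demand types arrive at rates $\lambda$ under control and $\lambda+\beta$ under treatment, and supply types arrive at rates $\gamma$. The experiment sees control and treated demand at rates $(1-\rho)\lambda$ and $\rho(\lambda+\beta)$. The estimand is the difference in expected matching value. We allow zero rates, values and discounts.

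**Corollary 2.** *Consider Poisson markets with any number of types, values in $[0,1]$, and total arrival rate at most $n$ on each side in each global state. One estimator has expected error $O(n/\sqrt{1+h})$ on all of them. Worst-case error $o(n)$ is achievable if and only if $h\to\infty$.*

The total variation distance from an unknown distribution on $m$ points to a known one can be estimated to constant accuracy from $O(m/\log m)$ samples [VV]. For earth mover's distance in a general metric, the best bound we know is the plug-in bound $O(m)$. The truth lies strictly between.

**Corollary 3.** *Let $s(m,\varepsilon)$ be the number of samples from an unknown distribution needed to estimate its earth mover's distance to a known distribution, within $\varepsilon$ and with probability $2/3$. Take the worst case over known $m$-point metric spaces of diameter at most 1. Then $s(m,\varepsilon)=o(m)$ for every fixed $\varepsilon>0$. For every $j\ge1$ there is $\varepsilon>0$ such that $s(m,\varepsilon)\ge m/\log^{(j)}m$ for all large $m$.*

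These results are information-theoretic. The estimator is not computationally efficient, and the constants are far from practical. The exact height of the tower remains open.

**Notation.** In a bipartite graph with sides $L,R$, we write $\nu$ for the matching number and $\Gamma(T)$ for the neighborhood of $T$. A *rate-$p$ sample* contains each customer independently with probability $p$.

We use the theorems of Kőnig, Egerváry and Hall, and the Hoeffding–McDiarmid inequality. The latter says that if each of $n$ independent variables can change $f$ by at most $a$, then $\Pr(f-\mathbb Ef\ge t)\le e^{-2t^2/(na^2)}$.

## 2. The upper bound

Each arm of the experiment contains a rate-$\rho$ sample of its value vectors. So it suffices to estimate $\Phi(v)$ from such a sample.

The plan is to guess the high-degree part of a minimum vertex cover from a short list, and to estimate the sparse remainder with a polynomial. We arrange a gap between two degree scales. This makes the list short enough that the estimate is accurate for all guesses at once.

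### 2.1 Removing the weights

We use the unfolding of [KLST]. Fix an integer $W$ and let $w_{ij}=\lfloor Wv_{ij}\rfloor$. Define an unweighted graph $G$ with $L=[n]\times[W]$ and $R=[m]\times[W]$, joining $(i,a)$ to $(j,b)$ when $a+b=w_{ij}+1$. Put $N=|L|=nW$.

Each matched pair $ij$ gives $w_{ij}$ disjoint edges of $G$, so $\nu(G)\ge\Phi(w)$. Conversely, let $(y,p)$ be an optimal nonnegative integer dual solution, so that $y_i+p_j\ge w_{ij}$. The vertices $(i,a)$ with $a\le y_i$ and $(j,b)$ with $b\le p_j$ cover $G$. Hence $\nu(G)=\Phi(w)$, and
$$|\nu(G)/W-\Phi(v)|\le n/W.\tag{1}$$
Sampling a customer reveals the neighborhoods of that customer's $W$ left vertices.

### 2.2 Sparse graphs

In this subsection $u$ is an integer larger than an absolute constant, and
$$Q=\lceil e^{3u^2}\rceil,\qquad k=\lceil Q^{3/4}\rceil.$$
A closed walk starting on the left is *balanced* if it traverses each edge equally often in both directions.

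**Lemma 4.** *There are $c_1,\dots,c_k$, depending only on $u$, with $\sum_t|c_t|\le6^k$ and the following property. If $H$ has $N$ left vertices, left degrees at most $u$ and right degrees at most $Q$, then*
$$F(H):=\sum_{t=1}^kc_t\cdot\#\{\text{balanced walks of length }2t\text{ in }H\}$$
*satisfies $|F(H)-\nu(H)|\le2N/u$.*

*Proof.* Let $M$ be the biadjacency matrix of $H$ with each 1 replaced by an independent uniform point on the complex unit circle. Then $\mathbb E\operatorname{tr}(MM^*)^t$ counts the balanced walks of length $2t$. The eigenvalues $\sigma_1\ge\sigma_2\ge\cdots$ of $MM^*$ lie in $[0,uQ]$ and sum to at most $uN$. At most $r=\nu(H)$ of them are nonzero.

We control small eigenvalues with a determinant, as in Lück's approximation theorem [L]. Let $M_0$ be the $r\times r$ submatrix on the vertices of a maximum matching. By Cauchy–Binet, $\sigma_1\cdots\sigma_r\ge|\det M_0|^2$.

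Now $\det M_0$ is a nonzero multi-affine polynomial in the entries, with integer coefficients. Jensen's formula gives $\mathbb E_z\ln|az+b|=\max(\ln|a|,\ln|b|)$. Applying it one variable at a time gives $\mathbb E\ln|\det M_0|\ge0$. If $r_0$ of $\sigma_1,\dots,\sigma_r$ are below $e^{-u^2}$, then $\sum_{t\le r}\ln\sigma_t\le uN-u^2r_0$. Therefore $\mathbb Er_0\le N/u$.

Writing $x=uQ\sin^2\theta$, define
$$P(x)=1-\Big(\frac{\sin k\theta}{k\sin\theta}\Big)^2=1-\sum_{|j|<k}\frac{k-|j|}{k^2}\,T_{|j|}\Big(1-\frac{2x}{uQ}\Big),$$
where $T_j$ is the Chebyshev polynomial. Since $P(0)=0$, we can write $P(x)=\sum_{t\ge1}c_tx^t$. The coefficients of $T_j(1-2y)$ alternate in sign, so their absolute values sum to $T_j(3)\le6^j$. Hence $\sum_t|c_t|\le6^k$.

On $[0,uQ]$ we have $0\le P\le1$. On $[e^{-u^2},uQ]$ we have $1-P(x)\le uQ/(k^2x)\le1/u$. Thus
$$(1-1/u)(r-r_0)\le\operatorname{tr}P(MM^*)\le r.$$
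Take expectations. ∎

The next lemma drops the bound on right degrees. It relies on $k$ being much smaller than $Q$.

**Lemma 5.** *Let $W\le u$, and let $H$ have left side $[n]\times[W]$ and left degrees at most $u$. From the neighborhoods of two independent samples $Y,Z$, of rates $u^{-2}$ and $u^{-1}$, one can compute $\hat\nu(H)$ with*
$$\Pr\big(|\hat\nu(H)-\nu(H)|>7N/u\big)\le4\exp(-ne^{-Q}).$$

*Proof.* Define $\hat F$ like $F$, but give each walk the extra weight $u^g$, where $g\le k$ is the number of distinct customers it visits. Write $H'[Z]$ for the restriction of a graph $H'$ to the customers in $Z$. For fixed $H'$ we have $\mathbb E\hat F(H'[Z])=F(H')$.

In a graph of maximum degree $Q$, an edge lies on at most $2tQ^{2t}$ closed walks of length $2t$. Deleting it therefore changes $\hat F$ by at most
$$6^k\cdot2kQ^{2k}u^k\le\Lambda:=\exp(Q^{0.8}).$$

Obtain $H_1$ from $H$ by deleting every right vertex adjacent to a customer in $Y$. Delete from $H_1[Z]$ every right vertex whose degree there exceeds $Q$. Let $\hat\nu(H)$ be the value of $\hat F$ on the result.

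For the analysis, obtain $H_2$ from $H_1$ by deleting every right vertex of degree greater than $Q$. Let $e_0$ be the number of edges this removes. Then
$$|\hat\nu(H)-\hat F(H_2[Z])|\le\Lambda e_0.$$
We bound three sources of error.

*(a) Deleted vertices.* With failure probability at most $e^{-2n/u^4}$, we have $|Y|\le2n/u^2$. Then
$$0\le\nu(H)-\nu(H_2)\le uW|Y|+uN/Q\le3N/u.$$

*(b) High-degree vertices missed by $Y$.* For each right vertex of $H$ of degree greater than $Q$, split its neighbors into blocks of size between $Q$ and $2Q$. There are at most $uN/Q$ blocks. Let $e_1$ be $2Q$ times the number of blocks that $Y$ misses, so that $e_0\le e_1$. Each block involves at least $Q/u$ customers. Hence
$$\mathbb Ee_1\le2uNe^{-Q/u^3}\le N/(2u\Lambda).$$
One customer changes $e_1$ by at most $2QuW$. So $\Lambda e_0\le N/u$, with failure probability at most $\exp(-n/(8u^4\Lambda^2Q^2))$.

*(c) Sampling noise.* Given $Y$, one customer changes $\hat F(H_2[Z])$ by at most $uW\Lambda$. So $|\hat F(H_2[Z])-F(H_2)|\le N/u$, with failure probability at most $2\exp(-2n/(u^4\Lambda^2))$.

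Add these errors to the error $2N/u$ from Lemma 4, and use $8u^4\Lambda^2Q^2\le e^Q$. ∎

### 2.3 Arbitrary graphs

Let $W$ be an integer larger than an absolute constant. Set $\varepsilon=1/W$, $\pi=\rho/3$, and
$$D_0=\lceil(W/\pi)^8\rceil,\qquad D_{s+1}=2^{2^{2^{D_s}}}.$$

**Proposition 6.** *If $n\ge D_{W^2+1}$, then $\Phi(v)$ can be estimated from a rate-$\rho$ sample with expected error at most $9\varepsilon n$. The estimator uses only $n$, $\rho$, $W$ and the nonzero sampled vectors.*

*Proof.* Using extra randomness, turn the sample into three independent rate-$\pi$ samples. This is possible because their union has rate at most $\rho$. Call the first the *pilot*. The other two are thinned as needed for Lemma 5.

An *$s$-fingerprint* is a set of at most $2N/D_s$ left vertices belonging to pilot customers. The idea of describing a large set by the neighborhood of a small one comes from the container method [KW].

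For $X\subseteq R$, let $A_s(X)$ be the set of left vertices with more than $D_s^2$ neighbors outside $X$. Let $\hat a_s(X)$ be $1/\pi$ times the number of pilot vertices in $A_s(X)$.

**The estimator.** For each $0\le s<W^2$ and each $(s+1)$-fingerprint $T$, form a candidate as follows.

1. Start with $X=\Gamma(T)$.
2. While some $s$-fingerprint $T'$ satisfies
$$|\Gamma(T')\setminus\Gamma(T)|\le\varepsilon^2N\quad\text{and}\quad\hat a_s(X\cup\Gamma(T'))<\hat a_s(X)-\varepsilon N,$$
replace $X$ by $X\cup\Gamma(T')$. Break ties using a fixed order on the subsets of $R$.
3. Let $H$ be $G$ with all edges touching $X\cup A_s(X)$ deleted. Its left degrees are at most $u=D_s^2$. Using Lemma 5, compute
$$\hat U=|X|+\hat a_s(X)+\hat\nu(H).$$

Step 3 is possible because the neighborhood of a left vertex in $H$ is determined by $X$ and its neighborhood in $G$. Output the smallest $\hat U/W$, clipped to $[0,n]$.

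**Three likely events.** We use the fact that, for $x\le1/2$, an $N$-set has at most $e^{2N\sqrt x}$ subsets of size at most $xN$.

*(E1) For every $s<W^2$ and every $T\subseteq L$ with $|T|\le4WN/D_0$, the estimate $\hat a_s(\Gamma(T))$ is within $\varepsilon N$ of $|A_s(\Gamma(T))|$.*

Each estimate fails with probability at most $2e^{-2\pi^2\varepsilon^2n}$. By the choice of $D_0$, there are at most $e^{\pi^2\varepsilon^2n}$ such sets $T$. So (E1) fails with probability at most $2W^2e^{-\pi^2\varepsilon^2n}$.

*(E2) Every candidate has $|\hat\nu(H)-\nu(H)|\le\varepsilon N$.*

Condition on the pilot, which fixes all the graphs $H$. At scale $s$ we have $Q=\lceil e^{3D_s^4}\rceil$, so $D_{s+1}\ge32W^2e^{2Q}$. The number of candidates at this scale is thus at most
$$\exp\big(2N\sqrt{2/D_{s+1}}\big)\le\exp(ne^{-Q}/2).$$
By Lemma 5, (E2) fails with probability at most $4W^2\exp(-n/D_{W^2})$.

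For the third event, fix a minimum vertex cover $A^*\cup C^*$ of $G$, with $A^*\subseteq L$ and $C^*\subseteq R$. Put $I=L\setminus A^*$, so that $\Gamma(I)\subseteq C^*$ and $|C^*|\le N$. Realize the pilot as $\{i:\xi_i\le\pi\}$, with the $\xi_i$ independent and uniform on $[0,1]$. Let $T_s$ consist of the vertices of $I$ whose customer has $\xi_i\le1/D_s$.

*(E3) For every $s\le W^2$, the set $T_s$ is an $s$-fingerprint and $|I\cap A_s(\Gamma(T_s))|\le\varepsilon N$.*

The size condition fails with probability at most $e^{-2n/D_s^2}$. A right vertex with $d$ neighbors in $I$ lies outside $\Gamma(T_s)$ with probability at most $e^{-d/(WD_s)}$. Since $de^{-d/(WD_s)}\le WD_s$, the expected number of edges from $I$ to $R\setminus\Gamma(T_s)$ is at most $NWD_s$. By Markov's inequality, the second condition fails with probability at most $W^2/D_s\le W^{-6}$.

Since $n\ge D_{W^2+1}$, all these failure probabilities sum to at most $\varepsilon$. Assume from now on that the three events hold.

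**No candidate is too small.** Initially $\hat a_s(X)\le(1+\varepsilon)N$, so step 2 runs at most $W$ times. Every set examined there is the neighborhood of a union of at most $W+2$ fingerprints, so (E1) applies to it. Hence $\hat U$ is within $2\varepsilon N$ of
$$U=|X|+|A_s(X)|+\nu(H).$$
Deleting a vertex lowers the matching number by at most one, so $U\ge\nu(G)$.

**Some candidate is small enough.** The sets $\Gamma(T_0)\supseteq\dots\supseteq\Gamma(T_{W^2})$ all lie in $C^*$. So some $s<W^2$ has
$$|\Gamma(T_s)\setminus\Gamma(T_{s+1})|\le\varepsilon^2N.$$
Consider the candidate $(s,T_{s+1})$ and its final set $X$. Each round adds at most $\varepsilon^2N$ vertices, so $|X\setminus C^*|\le\varepsilon N$.

The fingerprint $T_s$ satisfies the first condition of step 2, so it must fail the second. By (E1),
$$|A_s(X)|-|A_s(X\cup\Gamma(T_s))|\le3\varepsilon N.$$
Also $A_s(X\cup\Gamma(T_s))\subseteq A_s(X)\cap A_s(\Gamma(T_s))$. With (E3), this gives $|A_s(X)\cap I|\le4\varepsilon N$.

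Finally, $(A^*\setminus A_s(X))\cup(C^*\setminus X)$ covers $H$. Therefore
$$U\le|X\cup C^*|+|A_s(X)\cup A^*|\le\nu(G)+5\varepsilon N.$$

It follows that $|\min\hat U-\nu(G)|\le7\varepsilon N$. Divide by $W$, then add $\varepsilon n$ for the rounding in (1) and $\varepsilon n$ for the failure event. ∎

**Proof of the upper bound in Theorem 1.** If $h$ is at most an absolute constant, use $\hat\Delta=0$. Otherwise take $W=\lfloor\sqrt h/2\rfloor$. Since $\log^*D_0\le\log^*(1/\rho)+W$,
$$\log^*D_{W^2+1}\le\log^*(1/\rho)+W+3W^2+3<\log^*n.$$
Apply Proposition 6 to each arm and subtract. ∎

## 3. The lower bound

We hide one bit in a market so that it changes the matching value but barely changes the distribution of the data. Each level of the construction costs a constant factor in value. In return, the logarithm of the inverse statistical distance grows almost exponentially.

### 3.1 Gadgets

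For a set $S$ of left vertices, let $\operatorname{def}(S)$ be the number left unmatched by a maximum matching from $S$ into $R$. By Hall's theorem,
$$\operatorname{def}(S)=\max_{T\subseteq S}\big(|T|-|\Gamma(T)|\big).$$

A *gadget of order $k\ge2$* is a bipartite graph together with two distributions $P_0,P_1$ of a set $S\subseteq L$ of *present* vertices. We call $b\in\{0,1\}$ the *state*. We require:

1. For each $b$, any two sets in the support of $P_b$ are related by a side-preserving automorphism of the graph.
2. $\operatorname{def}(S)=0$ in state 0, and $\operatorname{def}(S)=d\ge1$ in state 1.
3. For every $J\subseteq L$ with $|J|<k$, the law of $S\cap J$ is the same in both states.

By condition 1, both $|S|$ and $\operatorname{def}(S)$ are constant in each state. By condition 3, $|S|$ is the same in both states.

The *size* of the gadget is $V=|L|+|R|$, and its *gap* is $d/V$. Its *leakage* is the total variation distance between the two laws of $(Z,S\cap Z)$, where $Z$ is an independent rate-$\rho$ sample of $L$.

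**Lemma 7 (parity).** *For $\ell\ge2$ there is a gadget of order $\ell$ and size $6\ell+2$, with $d=1$ and leakage at most $4\rho(15/16)^{\ell-1}$.*

*Proof.* The right vertices are the pairs $(i,c)$ with $0\le i\le\ell$ and $c\in\mathbb F_2$, except $(\ell,1)$. One left vertex $o$ is adjacent to $(0,0)$. For $1\le i\le\ell$ and $a,c\in\mathbb F_2$, a left vertex $(i,a,c)$ is adjacent to $(i-1,c)$ and, if it exists, to $(i,c+a)$.

In state $b$, draw $a_1,\dots,a_\ell$ uniformly subject to $\sum_i a_i=b$. Let $S$ consist of $o$ and all the vertices $(i,a_i,c)$.

The graph on $S\cup R$ consists of two paths. If $b=0$, both have perfect matchings. If $b=1$, the path containing $o$ has one extra left vertex and the other has one extra right vertex. This gives condition 2.

For $0<i<\ell$, swapping $(i,0)$ with $(i,1)$ extends to an automorphism that flips $a_i$ and $a_{i+1}$. This gives condition 1.

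Any $\ell-1$ of the bits $a_i$ are uniform in both states, which gives condition 3. For the same reason, a sample is uninformative unless it meets all $\ell$ layers. That happens with probability $(1-(1-\rho)^4)^\ell\le4\rho(15/16)^{\ell-1}$. ∎

**Lemma 8 (composition).** *Let an outer gadget have parameters $V,d,k$. Let an inner gadget have parameters $V',d',k'$ and leakage at most $\eta\le1$. Then there is a gadget of size at most $VV'$, deficiency $dd'$, order $kk'$ and leakage at most $(V\eta)^k$.*

*Proof.* Replace each outer left vertex $x$ by a copy of the inner graph, and each outer right vertex by $d'$ clones. Join every left vertex of copy $x$ to all clones of the neighbors of $x$. The size is at most $VV'$.

Draw the outer set $S$ in state $b$. Then draw the copies independently, using state 1 for $x\in S$ and state 0 for $x\notin S$. Outer automorphisms lift to this graph, and inner automorphisms act within each copy. So condition 1 holds.

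Suppose a set $T$ of present vertices meets exactly the copies in a set $J$. Then
$$|T|-|\Gamma(T)|\le d'|J\cap S|-d'|\Gamma_{\rm out}(J)|\le d'\operatorname{def}(S).$$
Equality is attained by taking a maximizing outer set, and a maximizing inner set in each of its copies. So the deficiency is 0 in state 0 and $dd'$ in state 1.

A set of fewer than $kk'$ vertices has at least $k'$ vertices in fewer than $k$ copies. Its intersections with the other copies have laws that do not depend on $S$. By condition 3 for the outer gadget, the order is $kk'$.

The two inner observation laws can be written as $(1-\eta)\mu+\eta\mu_b$, with a common $\mu$. Call a copy *exposed* if it uses the second component. Copies are exposed independently of each other and of $S$. Given the exposed set $J$, the observation depends on $S$ only through $S\cap J$. So the leakage is at most $\Pr(|J|\ge k)\le(V\eta)^k$. ∎

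### 3.2 Restoring the gap

Composition multiplies orders but shrinks the gap. The next lemma restores the gap at polynomial cost, with no loss of order. The alternation of the two operations is modeled on Dinur's gap amplification [D]. Step 2 below is the direct-product step familiar from polarization [SV].

**Lemma 9 (amplification).** *There is an absolute constant $K\ge2$ such that a gadget of size $V$ and gap at least $\delta=2^{-10}$ yields a gadget of the same order, size at most $V^K$ and gap at least $1/32$.*

*Proof.* **Step 1: balance.** Let $r=|R|$. Since $S$ can be fully matched in state 0, we have $r\ge|S|\ge d\ge\delta V$. Add $r-|S|$ always-present left vertices adjacent to all of $R$. Then add isolated, never-present left vertices until there are $2V$ left vertices.

Now $|S|=r$. In state 0, $S$ has a perfect matching with $R$. In state 1, some $T\subseteq S$ has $|T|-|\Gamma(T)|\ge\delta r$.

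**Step 2: take a product.** Let $t=8/\delta^2$, $L_1=L^t$ and $R_1=R^t$. Two tuples are adjacent if they are adjacent in every coordinate. The present set is the product of $t$ independent draws of $S$, all in state $b$. It has size $|R_1|=p|L_1|$, where
$$p=\big(r/(2V)\big)^t\in[(\delta/2)^t,\,2^{-t}].$$
In state 0 it has a perfect matching with $R_1$.

In state 1, take the sets $T_1,\dots,T_t$ from Step 1 and put
$$f(x)=\#\{i:x_i\in T_i\},\qquad g(y)=\#\{i:y_i\in\Gamma(T_i)\}.$$
Every edge $xy$ has $g(y)\ge f(x)$. But for a uniform present $x$ and a uniform $y\in R_1$, we have $\mathbb Ef-\mathbb Eg\ge\delta t$. Let $\theta$ be the midpoint of the two means.

The present $x$ with $f(x)\le\theta$, together with the $y$ with $g(y)\ge\theta$, cover all edges at present vertices. By Hoeffding's inequality, each part of this cover has size at most $e^{-\delta^2t/2}|R_1|\le|R_1|/50$.

**Step 3: restore the density of present vertices.** Let $s=\lfloor1/(10p)\rfloor$, so that $1/20\le sp\le1/10$. Draw independent present sets $S^1,\dots,S^s$ from Step 2, all in state $b$.

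Let $L_2=L_1^s$. Let $R_2$ consist of the $s$-tuples with one entry in $R_1$ and all other entries in $L_1$. Join $x\in L_2$ to each tuple obtained by replacing one entry of $x$ by a neighbor of that entry.

Call the entry in position $i$ *marked* if it lies in $S^i$. Declare $x\in L_2$ present if it has exactly one marked entry. The number of present vertices is
$$M=sp(1-p)^{s-1}|L_1|^s.$$
Exactly $M$ right tuples have no marked entry. Since $|R_2|=sp|L_1|^s$ and $(1-p)^{s-1}\ge9/10$,
$$|R_2|\le\tfrac{10}9M,\qquad|L_2|+|R_2|\le24M.$$

In state 0, replace the marked entry of each present tuple by its partner in the perfect matching from Step 2. This map is injective, so the deficiency is 0.

In state 1, an edge from a present tuple either keeps or replaces its marked entry.

- Edges that keep it are covered by the right tuples that have a marked entry. There are $|R_2|-M\le M/9$ of these.
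- Edges that replace it end at right tuples with no marked entry. Using the covers from Step 2, they are covered by at most $M/50$ present tuples and at most $M/50$ such right tuples.

The whole cover has size less than $M/4$. So the deficiency is at least $3M/4$, and the gap is at least $1/32$.

Automorphisms act coordinatewise, so condition 1 persists. The presence of a vertex of $L_2$ depends on one vertex in each of $st$ independent draws of the original gadget. So the order is preserved. The size is at most $2(2V)^{st}$, and $s$ and $t$ are bounded by absolute constants. ∎

**Lemma 10.** *There are absolute constants $\alpha>0$ and $x_*\ge1$ such that for every $x\ge x_*$, some gadget has size at most $2^x$, gap at least $1/32$ and order at least $2^{x^\alpha}$.*

*Proof.* Start from Lemma 7 with $\ell=2$, which has size 14 and gap $1/14$. Repeatedly compose the current gadget with itself and apply Lemma 9. After $j$ rounds, the order is $2^{2^j}$ and the logarithm of the size is at most $(2K)^{j+1}$.

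Take the largest $j$ with $(2K)^{j+1}\le x$. Then $2^{j+2}>x^{1/\log(2K)}$, so $\alpha=1/(2\log(2K))$ works for large $x$. ∎

### 3.3 The tower

**Proposition 11.** *There is an absolute constant $c_1>0$ such that the following holds for all $n$ above an absolute constant and all $\rho\le1/2$. Some gadget has size at most $n$, deficiency $d\ge c_12^{-10h}n$ and leakage at most $1/n$.*

*Proof.* Put $\psi(x)=2(\log x)^{1/\alpha}$. Fix a constant $B$ such that all $x\ge B$ satisfy
$$2x_*\le\psi(x)\le x/8,\qquad\psi(\psi(x))\le\log x.$$

Suppose $x\ge B$ and an inner gadget has leakage at most $2^{-\psi(x)}$. Lemma 10 provides an outer gadget of size at most $2^{\psi(x)/2}$ and order at least $x$. By Lemma 8, the composition has leakage at most
$$2^{-x\psi(x)/2}\le2^{-x},\tag{2}$$
and its gap is at least $1/32$ times the inner gap.

Set $x_0=2\log n$ and $x_{j+1}=\psi(x_j)$. Stop at the first $J$ with $x_J\le B+\log(1/\rho)$. Every two steps lower $\log^*$ by at least one. So if $J>2i$, then
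$$\log^*(1/\rho)-1\le\log^*x_{2i}\le\log^*n-i.$$
Hence $J\le2h+4$.

Lemma 7 gives a gadget of constant size $V_0$ with leakage at most $2^{-B}\rho\le2^{-x_J}$. Apply (2) for $x=x_{J-1},\dots,x_0$ in turn. The result has leakage at most $n^{-2}$, gap at least $32^{-J}/V_0$, and size
$$V\le V_0\,2^{(x_1+\dots+x_J)/2}\le V_0\,n^{1/7}\le n.$$

Take $\lfloor n/V\rfloor$ disjoint independent copies, all in the same state. The leakage is at most $1/n$, and the deficiency is at least $32^{-2h-4}n/(2V_0)$. ∎

**Proof of the lower bound in Theorem 1.** Make the left vertices of this gadget the customers, adding customers who never request to reach $n$. Give each edge value 1. Nobody requests under control, and exactly the customers in $S$ request under treatment.

Then $\Delta=|S|-\operatorname{def}(S)$ takes two fixed values, one in each state, at distance $d$. The data are a function of $(Z,S\cap Z)$, so their two laws are within $1/n$ in total variation. By Le Cam's two-point bound, every estimator has expected error at least $\frac d2(1-\frac1n)\ge d/4$ in one of the states. It therefore has at least this error on some fixed market.

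For bounded $n$, use a single customer whose request under treatment is unknown. It goes unobserved with probability at least $1/2$, so $\mathrm{Risk}(n,\rho)\ge1/(4n)$. ∎

## 4. Proofs of the corollaries

Both lower bounds use one observation. From $(Z,S\cap Z)$ at rate $\rho$, we can simulate independent $\mathrm{Poisson}(\rho)$ counts on the elements of $S$. This is because such a count is positive with probability $1-e^{-\rho}\le\rho$.

**Proof of Corollary 2.** The observed treated requests are a rate-$\rho$ sample of a Poisson population with rates $\lambda+\beta$. This population has at most $2n$ members, except with probability $e^{-\Omega(n)}$. Condition on it and on the supply, pad it to $2n$ customers with zero vectors, and apply Proposition 6.

One arrival changes $\Phi$ by at most 1, so $\operatorname{Var}\Phi\le2n$ by the Poisson Poincaré inequality. Replacing $\Phi$ by its expectation thus costs $O(\sqrt n)$. The control arm is handled in the same way.

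Conversely, suppose $h\le h_0$ along a sequence $n\to\infty$. Then $\rho\to0$. Fix a large integer $\kappa$, and take the gadget of Proposition 11 for $n'=\lfloor n/\kappa\rfloor$ and $\rho'=\kappa\rho$. For large $n$ we have $h(n',\rho')\le h_0+1$.

Give each vertex of $S$ demand rate $\kappa$ under treatment and each right vertex supply rate $\kappa$. Set all other rates to zero. The data can be simulated from the rate-$\rho'$ observation, so their two laws are within $1/n'$.

Each count has mean absolute deviation at most $\sqrt\kappa$. So the expected value under global treatment is within $n'\sqrt\kappa$ of $\kappa(|S|-\operatorname{def}(S))$. The estimands in the two states therefore differ by at least
$$\big(c_12^{-10(h_0+1)}\kappa-2\sqrt\kappa\big)n'.$$
For large fixed $\kappa$ this is $\Omega(n)$, so error $o(n)$ is impossible. ∎

**Proof of Corollary 3.** For the upper bound, fix $0<\rho\le1/2$ and let $n=\lceil C'm/\varepsilon^2\rceil$, with $C'$ a large constant. Let the customers be $n$ independent draws from the unknown distribution. Place $n$ suppliers so that their empirical distribution is within $m/n$ of the known one in $\ell_1$. Let a match have value 1 minus its distance.

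Then $1-\Phi/n$ is the earth mover's distance between the two empirical distributions. It differs from the target by at most $\sqrt{m/n}+m/n$ in expectation. As $m\to\infty$, Proposition 6 estimates $\Phi/n$ with error $o(1)$ while reading only $\mathrm{Binomial}(n,\rho)$ of the draws. Since $\rho$ is arbitrary, $s(m,\varepsilon)=o(m)$.

For the lower bound, apply Proposition 11 with $n=\lfloor m/2\rfloor$ and $\rho=1/\log^{(j+1)}m$. Then $h\le j+1$, so $|S|\ge d=\Omega_j(m)$. Add always-present left vertices adjacent to all of $R$ until $|S|=|R|$. This leaves the deficiency unchanged and uses at most $m$ points in all.

Put adjacent points at distance $1/2$, and all other distinct pairs at distance 1. The earth mover's distance between the uniform distributions on $S$ and on $R$ is
$$\frac12+\frac{\operatorname{def}(S)}{2|R|},$$
which differs by $\Omega_j(1)$ between the two states.

The observation has leakage $o(1)$, and it simulates $\mathrm{Poisson}(\rho|S|)$ independent uniform draws from $S$. With probability tending to 1, this is more than $m/\log^{(j)}m$ draws. So that many samples cannot distinguish the two states. ∎
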